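# Branch-and-cut with $q$-row cuts needs $n^{\Theta(n-q)}$ nodes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider branch-and-cut in $n$ integer variables, where each step may use the integrality of any $q$ integer linear forms. We show that the worst-case tree size is $n^{\Theta(n-q)}$ for all $1\le q\le n-O(n\log\log n/\log n)$. The lower bound holds for a parallelepiped with $O(\log^2 n)$-bit coefficients. For $q=1$ it shows that the $n^{O(n)}$ bounds of Lenstra for branch-and-bound and of Cook, Coullard and Turán for cutting planes are optimal up to the constant in the exponent. The previous lower bounds were $2^{\Omega(n)}$. Cuts from $99\%$ of the rows improve at most that constant.

## 1. Introduction

Balas and Qualizza [BQ] derive cuts from $q$ rows of the simplex tableau and ask how far the resulting relaxation is from the integer hull. Behind their work, and the literature on multi-row cuts that followed [ALWW], is a broader question. Does using the integrality of several variables at once make integer programs fundamentally easier for branch-and-cut? We answer this question in the worst case.

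### The model

Let $P\subseteq\mathbb R^n\times\mathbb R^p$ be convex, where the first $n$ coordinates $x$ must be integers. A **$q$-row refutation** of $P$ is a finite rooted tree whose nodes are labelled by convex sets. The root is labelled $P$ and the leaves are labelled $\emptyset$. At an internal node with label $Q$ there are a matrix $A\in\mathbb Z^{q\times n}$ and closed halfspaces $H_1,\dots,H_k$ such that

$$\{(x,s)\in Q: Ax\in\mathbb Z^q\}\subseteq H_1\cup\dots\cup H_k,$$

and the children are labelled $Q\cap H_i$. The *size* is the number of nodes. Coefficients are unrestricted, $A$ may change from node to node, and finding a step costs nothing.

A step with $k=1$ is a **$q$-row cut**. The case $q=1$ includes Chvátal–Gomory cuts, split cuts and branching on general disjunctions (Stabbing Planes). General $q$ includes intersection cuts from all $q$-dimensional lattice-free sets, $q$-branch split cuts, and the cross-polytope cuts of [BQ] with their standard modularization. Liftings that use the integrality of further independent forms count as using more rows.

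### Previous results

* **Upper bounds.** For $q=1$, size $n^{O(n)}$ always suffices. This is due to Lenstra [Le] for branching and to Cook, Coullard and Turán [CCT] for Chvátal–Gomory cuts. Reis and Rothvoss [RR] solve integer programs in time $(\log n)^{O(n)}$ by enumerating lattice points in projections of arbitrary dimension.
* **Lower bounds in the dimension.** The best bounds I know are of order $2^n$. Chvátal, Cook and Hartmann [CCH] proved $2^n/n$ for cuts. Dadush and Tiwari [DT] proved it for branching, and Dey, Dubey and Molinaro [DDM] sharpened their bound. These instances have exponentially many inequalities or use continuous variables.
* **Compact pure integer programs.** For general branch-and-bound, the best bound I know is due to Gläser and Pfetsch [GP], who extend the interpolation method of Pudlák [Pu] and Dash [Da]. It is $2^{\Omega(n^{1/6-\epsilon})}$, or $2^{\Omega(L^{1/12-\epsilon})}$ in the encoding length $L$.
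* **Closures.** Averkov, Basu and Paat [ABP] determine when one round of intersection cuts approximates the corner polyhedron. Bhardwaj and Narayanan [BN] show that polynomially many rounds of all split cuts reach the integer hull of a rational pure integer program. Neither result bounds the number of cuts.

### New results

**Theorem 1.** Let $n$ be sufficiently large and $1\le q\le n-10^5\,n\log\log n/\log n$. Put $m=n-q$ and $\Gamma=n^{m/(100n)}$.

**(a)** There is a parallelepiped $P\subset\mathbb R^n$ with no integer point such that every $q$-row refutation of $P$ has size greater than $n^{m/7000}$. It is given by $2n$ inequalities with $O(\log^2n)$-bit integer coefficients. Even its dilate by $\Gamma$ about its centre has no integer point.

**(b)** There is a rational corner relaxation $x=f+\sum_{j=1}^{2n}r^js_j$, $s\ge0$, $x\in\mathbb Z^n$, for which $\sum_j s_j\ge1$ is an intersection cut, while deriving even $\sum_j s_j\ge1/\Gamma$ takes more than $n^{m/7000}-1$ successive $q$-row cuts.

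**(c)** Every compact convex set with no mixed-integer point has a $q$-row refutation of size $n^{O(m)}$.

Parts (a) and (b) are new. Part (c) is Lenstra's argument stopped early.

For $q=1$, part (a) gives the bound $n^{\Omega(n)}=2^{\Omega(\sqrt L)}$. For fixed $\eta>0$, it shows that no branch-and-cut method using at most $(1-\eta)n$ rows per step can match the running time of [RR], whatever its selection rules.

The instances come from random lattices and have general integer variables. I claim no new bound for 0–1 programs, and I have not optimized the constants.

The lower bounds follow from a geometric theorem. A **binary space partition** of a set $K$ is a finite binary tree in which the two edges leaving each internal node are labelled by complementary halfspaces. The *cell* of a leaf is the intersection of $K$ with the labels on its path. Halfspaces may be open or closed, and we also allow $\emptyset$ and the whole space.

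For a full-rank lattice $\Lambda\subset\mathbb R^n$, a **module** is a primitive sublattice of the dual lattice $\Lambda^*$. The zero module has determinant $1$.

**Theorem 2.** Let $n,q,m$ be as in Theorem 1 and put $E=n^{m/1000}$. Suppose that every module $M$ satisfies

* **(H1)** $\det M\ge n^{\operatorname{rk}M/5}$ if $\operatorname{rk}M\le n/2$;
* **(H2)** $\det M\ge E^3$ if $n/2<\operatorname{rk}M\le n-m/2$.

Let $K$ be a translate of $[0,1]^n$. Then every binary space partition of $K$ with at most $E^{1/7}$ cells has a cell with the following property: for all $y_1,\dots,y_q\in\Lambda^*$, it contains a point $x$ with every $\langle y_i,x\rangle\in\mathbb Z$.

### Idea of the proof

An adversary walks down the tree, keeping a convex set $U$ of large volume inside a lattice flat. A single cut can remove much of this volume at the cost of one node, so the adversary cannot afford to obey every cut. It keeps the part that was cut off, provided that this part is *enumerable*, meaning certified lattice-free by an enumeration over modules of small determinant.

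Lemma 4 shows that, for any halfspace, either the adversary can move into it, or it can make it enumerable by deleting very little volume. Lemma 6 shows that the final set has a large core which avoids all enumerable halfspaces at once.

Deleting a small error set at each node is an idea borrowed from dag-like lifting [GGKS]. The proof uses no interpolation or circuit lower bounds.

## 2. Notation and tools

Sections 2–6 assume the hypotheses of Theorem 2.

### Flats

For a module $M$, an *$M$-flat* $F$ is a translate of $M^\perp$, and we put $\operatorname{rk}F=\operatorname{rk}M$. The flat is *integral* if every $y\in M$ takes an integer value on it. For $X\subseteq F$ put
$$|X|=|X|_F=\operatorname{vol}_{\dim F}(X)/\det M.$$

Let $M\subsetneq M'$ be modules of relative rank $j=\operatorname{rk}M'-\operatorname{rk}M$. Extend a basis of $M$ by $y_1,\dots,y_j$ to a basis of $M'$, and put
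$$\pi(x)=\pi_{M'/M}(x)=(\langle y_i,x\rangle)_{i\le j}.$$
The fibres of $\pi:F\to\mathbb R^j$ are the $M'$-flats in $F$. If $F$ is integral, the integral fibres are those over $\mathbb Z^j$. The Jacobian of $\pi$ on $F$ is $\det M'/\det M$, so
$$|X|=\int_{\mathbb R^j}|X\cap\pi^{-1}(z)|\,dz.\tag{1}$$

A *quotient map* is an integer matrix $\varphi$ that maps $\mathbb Z^j$ onto some $\mathbb Z^i$ with $i\ge1$. The maps $\varphi\pi$ are the maps $\pi_{A/M}$ for the modules $M\subsetneq A\subseteq M'$. We write $A\vee A'$ for the smallest module containing $A$ and $A'$.

### Published results used

**(T1) Convexity.**

* A halfspace containing the centroid of a convex body contains at least a $1/e$ fraction of its volume [Gr].
* Marginals of log-concave functions are log-concave (Prékopa; see [AGM]).
* A convex body $L\subset\mathbb R^j$ has $\operatorname{vol}(L-L)\le4^j\operatorname{vol}L$ (Rogers–Shephard; see [AGM]).
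* A log-concave density on $\mathbb R$ with standard deviation $v$ is at most $1/v$ [LV].
* Sections of the unit cube of codimension $j$ have volume at most $2^{j/2}$ [Ba].

By the last fact, every $M$-flat $F$ satisfies
$$|K\cap F|\le2^{\operatorname{rk}M}/\det M.\tag{2}$$

**(T2) Subspace flatness** [RR]. There is an absolute constant $c_1\ge1$ such that the following holds with $\kappa=c_1\log^3n$. Let $j\le n$ and let $X\subset\mathbb R^j$ be bounded and convex. If $\operatorname{vol}(\varphi X)\ge\kappa^i$ for every quotient map $\varphi:\mathbb Z^j\to\mathbb Z^i$, then every translate of $X$ meets $\mathbb Z^j$. Doubling the constant of [RR] covers sets that are not closed.

**(T3) The $\ell$-position.** For every symmetric convex body $R\subset\mathbb R^d$ there is a centred Gaussian vector $g$, with covariance $\Sigma$, such that
$$(\mathbb E\|g\|_R^2)^{1/2}=\tfrac1{400},\qquad(\det\Sigma)^{1/2}\ge\frac{\operatorname{vol}R}{(c_2\log2d)^d},$$
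where $c_2$ is absolute.

Indeed, let $z$ be a standard Gaussian vector. The theorem of Figiel, Tomczak-Jaegermann and Pisier [AGM] gives $R'=T^{-1}R$ with $(\mathbb E\|z\|_{R'}^2)^{1/2}=1/400$ and $\mathbb E\max_{x\in R'}\langle x,z\rangle=O(d\log2d)$. Urysohn's inequality then gives $\operatorname{vol}R'\le(c_2\log2d)^d$. Take $g=Tz$.

**(T4) Ehrhard's inequality** [Eh]. Let $\gamma$ be the standard Gaussian measure and $\Phi$ the normal distribution function. Then $\Phi^{-1}\circ\gamma$ is concave under Minkowski combinations of convex sets.

**(T5) Submodularity** (see [Gra]). Primitive sublattices of a Euclidean lattice satisfy
$$\det(A\vee A')\det(A\cap A')\le\det A\,\det A'.$$

### Parameters

Put $\sigma=2\kappa$, $\rho=5000\sigma$ and $\tau=60\rho^2$. Since $\tau=O(\log^6n)$ and $E^{1/10}\ge(\log n)^{10n}$, for large $n$ we have
$$(2\tau)^n\le E^{1/10}.\tag{3}$$
By (H1),
$$\operatorname{rk}M\le n/2\ \text{ and }\ \det M\le E^{10}\quad\Longrightarrow\quad\operatorname{rk}M\le m/20.\tag{4}$$

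### Three definitions

A module is **low** if its rank is at most $n/2$ and its determinant is at most $E$.

A set $X$ is **enumerable in** an integral $M$-flat $G$ if one of the following holds:

* $X\cap G=\emptyset$;
* there is a low module $M'\supsetneq M$ such that $X$ is enumerable in every integral $M'$-flat contained in $G$.

The recursion is well founded because ranks increase. Subsets of enumerable sets are enumerable.

A convex subset $X$ of an $M$-flat is **$\delta$-robust** if $|X|\ge2\delta$ and
$$|X\setminus\pi_{M'/M}^{-1}(T)|>\delta$$
whenever $M'\supsetneq M$ has rank at most $n/2$ and relative rank $j$, and $T\subset\mathbb R^j$ is measurable with $\operatorname{vol}T\le\sigma^j$.

## 3. Depth

Let $U$ be a bounded convex subset of a flat $F$. The *depth* of $x\in F$ is
$$d_U(x)=\inf\{|U\cap H'|:\ H'\text{ is a closed halfspace of }F\text{ containing }x\}.$$
Depth is monotone in $U$. For a subflat $G$, the depth $d_{U\cap G}$ is computed in $G$.

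**Lemma 1.**

(i) Let $Z\subseteq F$ be convex with $d_U\le\delta$ on $Z$. Then some convex $U'\subseteq U\setminus Z$ has $|U\setminus U'|\le e\delta$.

(ii) If $d_U(x)>0$, then $x$ is the centroid of a convex set $Q\subseteq U$ with $|Q|\ge d_U(x)$.

*Proof.* (i) Assume $Z\ne\emptyset$. The set $D=\{d_U>\delta\}$ is convex and disjoint from $Z$. If $D$ is empty, then $|U|\le e\delta$ by (T1), and we take $U'=\emptyset$.

Otherwise there is a closed halfspace $H'\supseteq Z$ of $F$ whose interior misses $D$. If $|U\cap H'|>e\delta$, then the centroid of $U\cap H'$ lies in the interior of $H'$, and by (T1) it has depth greater than $\delta$. This is impossible, so $U'=U\setminus H'$ works.

(ii) The point $x$ is interior to $U$ in $F$. Hence
$$\theta\mapsto\int_U\max\{0,\,1+\langle\theta,z-x\rangle\}\,dz$$
is differentiable and coercive on the direction space of $F$. Let $\theta$ be a minimizer and put $Q=U\cap\{z:1+\langle\theta,z-x\rangle\ge0\}$. The gradient $\int_Q(z-x)\,dz$ vanishes, so $x$ is the centroid of $Q$. The halfspace defining $Q$ contains $x$, so $|Q|\ge d_U(x)$. ∎

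The loss in the next lemma depends on the codimension of the slice and not on $n$.

**Lemma 2 (slicing).** Let $U$ be a bounded convex subset of an $M$-flat $F$. Let $M'\supsetneq M$ have relative rank $j$ and rank less than $n$, and put $\pi=\pi_{M'/M}$. Let $H$ be a halfspace with $\operatorname{vol}\pi(U\cap H)\le V$. If $x\in F\cap H$ and $G$ is the $M'$-flat through $x$, then
$$d_U(x)\le30^j\,V\,d_{U\cap G}(x).$$

*Proof.* Assume $d_U(x)>0$. Take $Q$ from Lemma 1(ii), let $Y$ be uniform on $Q$, and put $f(z)=|Q\cap\pi^{-1}(z)|$. By (T1), $|Q\cap H|\ge|Q|/e$. So by (1), some $z_0$ has $f(z_0)\ge|Q|/(eV)$.

Integrating $f((z+z_0)/2)\ge\sqrt{f(z)f(z_0)}$ over $z$ gives $\mathbb E\sqrt{f(z_0)/f(\pi Y)}\le2^j$. By Jensen's inequality,
$$\mathbb E\log f(\pi Y)\ge\log\big(4^{-j}f(z_0)\big).$$

Let $\ell$ be a linear function that is not constant on $G$. The function
$$h(z,t)=|Q\cap\pi^{-1}(z)\cap\{\ell\ge t\}|$$
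is log-concave. Given $\pi Y$, the ratio $h(\pi Y,\ell(Y))/f(\pi Y)$ is uniform on $[0,1]$, so its logarithm has mean $-1$. Since $\mathbb EY=x$, Jensen's inequality gives
$$\log h(\pi x,\ell(x))\ge\mathbb E\log h(\pi Y,\ell(Y))=\mathbb E\log f(\pi Y)-1.$$

Thus every closed halfspace of $G$ containing $x$ meets $U$ in measure at least $|Q|/(e^24^jV)$. Finally, $e^24^j\le30^j$. ∎

## 4. Entering a halfspace or making it enumerable

**Lemma 3 (confinement).** Let $G$ be an $M$-flat, $U\subseteq K\cap G$ convex, $H$ a halfspace and $\delta>0$. Suppose that $X=U\cap H$ has $|X|\ge2\delta$ but is not $\delta$-robust. Then there are a module $M''\supsetneq M$, of rank at most $n/2$ and relative rank $i$, and a polytope $\Pi\subset\mathbb R^i$ such that:

1. $\Pi$ has at most $5^i$ facets, volume at most $\rho^i$, and at most $\rho^i$ integer points;
2. every $x\in G\cap H$ with $\pi_{M''/M}(x)\notin\Pi$ has $d_U(x)\le5^{-i}\delta$;
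3. $\det M''\le2^n\rho^i/\delta$.

*Proof.* Let $M'$, $j$ and $T$ witness that $X$ is not robust. Put $\pi=\pi_{M'/M}$ and $f(z)=|X\cap\pi^{-1}(z)|$. The function $f$ is log-concave. Its integral is at most $\delta$ outside $T$, hence at least $\delta$ on $T$. So some $z_0$ has $f(z_0)\ge\delta\sigma^{-j}$.

*Step 1: tails.* For $t\ge1$ let $L_t=\{f\ge\delta\sigma^{-j}e^{-tj}\}$. Markov's inequality outside $T$ gives
$$\operatorname{vol}L_1\le\sigma^j+e^j\sigma^j\le2(e\sigma)^j.$$
By log-concavity, $z_0+(L_t-z_0)/t\subseteq L_1$. Hence $\operatorname{vol}L_t\le2(et\sigma)^j$. Put $L=L_{10}$. Summing over the sets $L_{t+1}\setminus L_t$ gives
$$\int_{\mathbb R^j\setminus L}f\le2\delta\sum_{t=10}^\infty\big((t+1)e^{1-t}\big)^j\le2\delta\cdot400^{-j}\le200^{-j}\delta.\tag{5}$$
Let $\Omega$ be the closure of $7(L-L)$. By (T1),
$$\operatorname{vol}\Omega\le2(280e\sigma)^j\le(1600\sigma)^j.$$

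*Step 2: deep points project into $z_0+\Omega$.* Let $x\in G\cap H$ have $d_U(x)>5^{-j}\delta$. Take $Q$ from Lemma 1(ii) and let $Y$ be uniform on $Q$. By (T1) and (5),
$$\Pr[\pi Y\in L]\ge1/e-40^{-j}>1/3.$$

Let $\ell$ be a nonzero linear function on $\mathbb R^j$. Let $w$ be the length of the interval $\ell(L)$, and let $v$ be the standard deviation of $\ell(\pi Y)$. The density bound in (T1) gives $v\le3w$. By Chebyshev's inequality, the mean $\ell(\pi x)$ lies within $\sqrt3\,v\le6w$ of $\ell(L)$. Since $z_0\in L$, we get
$$\ell(\pi x-z_0)\le7w=\max_\Omega\ell.$$
This holds for every $\ell$, so $\pi x\in z_0+\Omega$.

*Step 3: few integer points.* Among the quotient maps $\varphi:\mathbb Z^j\to\mathbb Z^i$ with $\operatorname{vol}(\varphi\Omega)\le(1600\sigma)^i$, choose one with $i$ minimal. The identity is a candidate. Let $M''$ be the corresponding module.

Dilate $\varphi\Omega$ to a body $\Omega'\supseteq\varphi\Omega$ of volume exactly $(1600\sigma)^i$. By the minimality of $i$, (T2) applies to $\Omega'$. Hence $\Omega'$ contains a measurable fundamental domain of $\mathbb Z^i$. The translates of this domain by the integer points of $\varphi z_0+2\Omega'$ are disjoint and lie in $\varphi z_0+3\Omega'$. So there are at most $(4800\sigma)^i\le\rho^i$ such points.

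The unit sphere of the norm dual to $\|\cdot\|_{\Omega'}$ has a $\frac12$-net with at most $5^i$ points. Using them as facet normals gives a polytope $\Pi$ with
$$\varphi z_0+\Omega'\subseteq\Pi\subseteq\varphi z_0+2\Omega'.$$
This proves property 1. Property 2 follows from Step 2, since $i\le j$.

Finally, $\varphi L\subseteq\Pi$. By (5), the part of $X$ over $\Pi$ has measure at least $\delta$. By (1) and (2), it has measure at most $\rho^i2^n/\det M''$. This proves property 3. ∎

**Lemma 4 (dichotomy).** Let $F$ be an integral flat of rank at most $n/2$, let $U\subseteq K\cap F$ be convex, and let $H$ be a halfspace. Let $a\ge E^{-4/5}$, and write $\delta(G)=a\tau^{-\operatorname{rk}G}$. Then at least one of the following holds.

* **(A)** For some integral flat $G\subseteq F$ of rank at most $n/2$, the set $U\cap H\cap G$ is $\delta(G)$-robust in $G$.
* **(B)** There is a convex $U'\subseteq U$ with $|U\setminus U'|_F\le11\,\delta(F)$ such that $U'\cap H$ is enumerable in $F$.

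*Proof.* Assume that (A) fails. We build a finite tree of integral flats with root $F$, and attach convex *pieces* to each node $G$.

* If $|U\cap H\cap G|<2\delta(G)$, then $G$ has no children and one piece, $G\cap H$. On this piece $d_{U\cap G}\le2\delta(G)$.
* Otherwise apply Lemma 3 to $U\cap G$ and $\delta(G)$. It gives a module $M''$, a relative rank $i$, a polytope $\Pi_G$ and a projection $\pi_G$. The children of $G$ are the at most $\rho^i$ fibres of $\pi_G$ over $\Pi_G\cap\mathbb Z^i$. For each facet inequality of $\Pi_G$ there is one piece, consisting of the $x\in G\cap H$ for which $\pi_G(x)$ violates it. There are at most $5^i$ pieces, and $d_{U\cap G}\le5^{-i}\delta(G)$ on each.

In the second case $M''$ is low, because $\det M''\le(2\tau)^n/a\le E$ by (3). In both cases the depth bounds of the pieces of $G$ sum to at most $2\delta(G)$.

Now remove all pieces from $U$, one at a time, using Lemma 1(i) in the flat $F$. Treat ancestors before descendants. Let $U'$ be the resulting convex set.

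At a node of the first kind, $U'\cap H\cap G$ is empty. At a node of the second kind it projects into $\Pi_G$, so every integral $M''$-flat in $G$ that meets it is a child of $G$. By induction from the leaves, $U'\cap H$ is enumerable in $F$.

It remains to bound the measure removed. Consider a piece $Z$ of a node $G$, with path $F=G_0\supset\dots\supset G_k=G$. Put $J(G)=\operatorname{rk}G-\operatorname{rk}F$. Let $W\subseteq U$ be the current set when $Z$ is treated.

The pieces of $G_0,\dots,G_{k-1}$ have already been removed. Therefore $\pi_{G_l}(W\cap H\cap G_l)\subseteq\Pi_{G_l}$ for each $l<k$. Applying Lemma 2 along the path gives, for every $x\in Z$,
$$d_W(x)\le(30\rho)^{J(G)}\,d_{W\cap G}(x)\le(30\rho)^{J(G)}\,d_{U\cap G}(x).$$
By Lemma 1(i), removing all the pieces of $G$ costs at most
$$2e\,(30\rho)^{J(G)}\delta(G)=2e\,\delta(F)\,(2\rho)^{-J(G)}.$$

Give $G$ the weight $(2\rho)^{-J(G)}$. The children of a node together have at most $\rho^i(2\rho)^{-i}\le\frac12$ times its weight. So the total weight is at most $2$, and the total cost is at most $4e\,\delta(F)<11\,\delta(F)$. ∎

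## 5. A core that avoids all enumerable halfspaces

We first need a multidimensional form of an observation of Banaszczyk and Szarek [BS].

**Lemma 5.** Let $j,l\ge1$, and let $X\subset\mathbb R^j\times\mathbb R^l$ be bounded and convex, with standard Gaussian measure at least $\frac12$. Let $X_z$ be its fibre over $z\in\mathbb R^j$. Then $\{z:\gamma_l(X_z)\ge\frac12\}$ is convex and has Gaussian measure at least $\frac12$.

*Proof.* By (T4), $h(z)=\Phi^{-1}(\gamma_l(X_z))$ is concave, which gives convexity. By (T4) again, $u(t)=\Phi^{-1}(\gamma_j\{h\ge t\})$ is concave. Let $Z\in\mathbb R^j$ and $\xi,\xi'\in\mathbb R$ be independent standard Gaussians. Then
$$\tfrac12\le\gamma(X)=\Pr[h(Z)\ge\xi]=\Pr[\xi'\le u(\xi)].$$

So the convex planar set $\Theta=\{(t,w):w\le u(t)\}$ has Gaussian measure at least $\frac12$. Since $X$ is bounded, $\Theta$ lies in a quadrant $\{t\le t_0,\ w\le w_0\}$. If $\Theta$ missed the origin, it would also lie in a halfplane bounded by a line through the origin, and its measure would be less than $\frac12$. Hence $u(0)\ge0$, which is the claim. ∎

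**Lemma 6.** Let $F$ be an integral $M$-flat of rank at most $n/2$, and let $U\subseteq K\cap F$ be convex with $|U|\ge E^{-9/10}$. Suppose that $\operatorname{vol}\pi_{M'/M}(U)\ge\sigma^j$ for every $M'\supsetneq M$ of rank at most $n/2$ and relative rank $j$. Then there is $S\subseteq U$ such that:

(i) $S\cap H=\emptyset$ for every halfspace $H$ for which $U\cap H$ is enumerable in some integral flat containing $F$;

(ii) for all $y_1,\dots,y_q\in\Lambda^*$, some $x\in S$ has every $\langle y_i,x\rangle\in\mathbb Z$.

*Proof.* By (2) and (3), $M$ is low. By (H1), $\det M\ge1$, so $\operatorname{vol}U\ge E^{-9/10}$.

*Step 1: a Gaussian inside $U$.* The average of $\operatorname{vol}((U-x)\cap(x-U))$ over $x\in U$ is $2^{-\dim F}\operatorname{vol}U$. So there are a point $c$ and a symmetric convex body $R\subset M^\perp$ with
$$c+R\subseteq U,\qquad\operatorname{vol}R\ge3^{-n}\operatorname{vol}U.$$
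Take $g$ and $\Sigma$ from (T3). Since $R$ lies in the Euclidean ball of radius $\sqrt n$, we have $\operatorname{tr}\Sigma\le n$.

For a subspace $W\subseteq M^\perp$ of dimension $d$, let $\Sigma_W$ be the covariance of the orthogonal projection of $g$ onto $W$. The AM–GM inequality gives $(\det\Sigma_W)^{1/2}\le(n/d)^{d/2}\le2^n$. The same bound holds for the orthogonal complement $W'$ of $W$ in $M^\perp$. Fischer's inequality gives $\det\Sigma\le\det\Sigma_W\det\Sigma_{W'}$. Together with (T3) and (3), this yields
$$E^{-1}\le(\det\Sigma_W)^{1/2}\le2^n.$$

For a module $A\supseteq M$ define
$$D(A)=\big(\det\operatorname{Cov}\pi_{A/M}(g)\big)^{1/2},\qquad\psi(A)=D(A)\,\sigma^{-(\operatorname{rk}A-\operatorname{rk}M)},$$
with $D(M)=\psi(M)=1$. For $W=\operatorname{span}A\cap M^\perp$ we have $D(A)=(\det A/\det M)(\det\Sigma_W)^{1/2}$. Hence
$$E^{-3}\det A\le\psi(A)\le E\det A.\tag{6}$$
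Moreover, $D(A)$ is the determinant of $A/M$ under the quadratic form $y\mapsto\mathbb E\langle y,g\rangle^2$ on $\Lambda^*/M$. So (T5) gives
$$\psi(A\vee A')\,\psi(A\cap A')\le\psi(A)\,\psi(A').\tag{7}$$

*Step 2: closures.* Call a module $A\supseteq M$ *admissible* if $\operatorname{rk}A\le n/2$ and $\det A\le E^2$. A *closure* of an admissible $A$ is a minimizer of $\psi$ among the modules that contain $A$ and have rank at most $n/2$. Closures exist by (6), since only finitely many modules have determinant below a given bound. By (6) a closure has determinant at most $E^6$. By (4) its rank is therefore at most $m/20$.

*If $A\subseteq A'$ are admissible and $C$ is a closure of $A$, then some closure of $A'$ contains $C$.* To see this, let $C'$ be any closure of $A'$. Since $C\cap C'\supseteq A$, we have $\psi(C\cap C')\ge\psi(C)$. Then (7) gives $\psi(C\vee C')\le\psi(C')$. Also $\operatorname{rk}(C\vee C')\le m/10\le n/2$. So $C\vee C'$ is a closure of $A'$.

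*Step 3: passing to a smaller integral flat.* For $u\in F$ and a flat $G\subseteq F$, let $\gamma_G^u$ be the law of $u+g$ conditioned on $G$.

**Claim.** Let $M\subseteq C\subseteq C'$ be modules with $\operatorname{rk}C'<n$. Suppose that $\psi(A)\ge\psi(C)$ whenever $C\subseteq A\subseteq C'$. Let $G\subseteq F$ be an integral $C$-flat, and let $X$ be bounded and convex with $\gamma_G^u(X)\ge\frac12$. Then some integral $C'$-flat $G'\subseteq G$ has $\gamma_{G'}^u(X)\ge\frac12$.

To prove the claim, assume $C'\ne C$ and put $\pi=\pi_{C'/C}$. Let $Y$ be the set of $z$ for which $X$ has conditional measure at least $\frac12$ in $G\cap\pi^{-1}(z)$. It is bounded. By Lemma 5 it is convex and has measure at least $\frac12$ under the image of $\gamma_G^u$.

Let $\varphi$ be a quotient map onto $\mathbb Z^i$, with corresponding module $A$. The image of $\gamma_G^u$ under $\varphi\pi$ is Gaussian. By the Schur complement formula, its covariance has determinant $(D(A)/D(C))^2\ge\sigma^{2i}$. Its density is therefore at most $(2\sigma)^{-i}$. Since $\varphi Y$ has measure at least $\frac12$, we get $\operatorname{vol}(\varphi Y)\ge\sigma^i$. By (T2), $Y$ contains an integer point. This proves the claim.

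*Step 4: the core.* Let $C_0$ be a closure of $M$. There is $x_1\in U$ such that $x_0=(c+x_1)/2$ lies in an integral $C_0$-flat $F_0$. This is trivial if $C_0=M$. Otherwise it follows from (T2) applied to $\frac12\pi_{C_0/M}(U)$, using the hypothesis on projections and $\sigma=2\kappa$. Put
$$R_0=R\cap C_0^\perp,\qquad S=x_0+\tfrac14R_0.$$
For every $x\in S$ we have $x+\frac14R_0\subseteq x_0+\frac12R\subseteq U$.

Let $g_0$ be $g$ conditioned on $C_0^\perp$. Then $g$ is distributed as $g_0$ plus an independent centred Gaussian. So $\mathbb E\|g_0\|_R\le\mathbb E\|g\|_R\le1/400$. By Markov's inequality,
$$\gamma^x_{F_0}\big(x+\tfrac14R_0\big)\ge0.99\qquad\text{for all }x\in S.\tag{8}$$

*Proof of (ii).* Let $C'$ be the smallest module containing $C_0$ and $y_1,\dots,y_q$. Its rank is at most $q+m/20\le n-m/2$. Let $C_0\subseteq A\subseteq C'$.

* If $\operatorname{rk}A\le n/2$, then $\psi(A)\ge\psi(C_0)$ by the choice of $C_0$.
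* Otherwise (H2) and (6) give $\psi(A)\ge1=\psi(M)\ge\psi(C_0)$.

So the claim applies with $G=F_0$, $u=x_0$ and $X=S$. It gives an integral $C'$-flat that meets $S$.

*Proof of (i).* Suppose that $x\in S\cap H$ and that $U\cap H$ is enumerable in an integral $M_0$-flat $G_0\supseteq F$. Put
$$X=(x+\tfrac14R_0)\cap H\subseteq U\cap H.$$

We first find $u\in F_0$ with $\gamma^u_{F_0}(X)\ge\frac12$. If $H\supseteq F_0$, take $u=x$. Otherwise $H$ contains an open halfspace of $F_0$ with $x$ on its boundary. In coordinates in which $\gamma^x_{F_0}$ is standard, let $u$ be $x$ plus the inner unit normal of this halfspace. Then $\gamma^u_{F_0}(H)\ge\Phi(1)>0.84$. By (8) and Cauchy–Schwarz, the complement of $x+\frac14R_0$ has $\gamma^u_{F_0}$-measure at most $\sqrt{0.01e}<0.17$. So this $u$ works.

We now construct, for every $i\ge0$:

* an integral $M_i$-flat $G_i$ in which $U\cap H$ is enumerable, with $M\vee M_i$ admissible;
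* a closure $C_i$ of $M\vee M_i$;
* an integral $C_i$-flat $F_i\subseteq F\cap G_i$ with $\gamma^u_{F_i}(X)\ge\frac12$.

We already have these for $i=0$, because $M_0\subseteq M$.

Suppose we have them for $i$. Then $U\cap H$ meets $G_i$, so the definition of enumerability supplies a low module $M_{i+1}\supsetneq M_i$. Since $M$ is also low, (4), (T5) and (H1) show that $M\vee M_{i+1}$ is admissible. By Step 2 it has a closure $C_{i+1}\supseteq C_i$. The claim applies to $C_i\subseteq C_{i+1}$ because $C_i$ is a closure, and it gives $F_{i+1}\subseteq F_i$. Let $G_{i+1}$ be the $M_{i+1}$-flat containing $F_{i+1}$. It is integral and lies in $G_i$, so $U\cap H$ is enumerable in it.

The ranks of the $M_i$ thus increase forever, which is a contradiction. ∎

## 6. Proof of Theorem 2

Let the partition have $N\le E^{1/7}$ cells, and let $N_v$ be the number of leaves below a node $v$. At each internal node, call a child with the smaller value of $N_v$ *light* and the other *heavy*, breaking ties arbitrarily. Use the same names for the edges leading to them.

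Let $\ell(v)$ be the number of light edges on the path to $v$, so that $\ell(v)\le\log_2N$. Put
$$a_v=\frac{N_v}{2N\cdot11^{\ell(v)}}.$$
Then $a_v\ge\frac12N^{-5}\ge E^{-4/5}$.

Let $U$ be a convex subset of an integral flat $F$. We say that $(F,U)$ *follows* the path to $v$ if:

* $U\subseteq H$ for the label $H$ of each light edge on the path;
* for each heavy edge on the path, with $H$ the label of its light sibling, $U\cap H$ is enumerable in some integral flat containing $F$.

Both conditions persist when $F$ and $U$ shrink.

A *position* at $v$ is a pair $(F,U)$ that follows the path to $v$, has $\operatorname{rk}F\le n/2$, and in which $U\subseteq K\cap F$ is $a_v\tau^{-\operatorname{rk}F}$-robust.

The pair $(\mathbb R^n,K)$ is a position at the root. Indeed, $a_{\rm root}=\frac12$ and $|K|=1$. By (1), (2) and (H1), the part of $K$ over a set of volume at most $\sigma^j$ has measure at most $(2\sigma n^{-1/5})^j<\frac12$.

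Choose a node $v$ that has a position $(F,U)$ and is as far from the root as possible. Put $\delta=a_v\tau^{-\operatorname{rk}F}$. Follow heavy edges from $v$ to a leaf $v^*$. Let $w_1,\dots,w_k$ be the light children passed on the way, with edge labels $H_1,\dots,H_k$.

Starting from $U_0=U$, apply Lemma 4 successively to $U_{t-1}$, $H_t$ and $a_{w_t}$. Alternative (A) would give a position at $w_t$, contrary to the choice of $v$. So (B) holds each time and gives a convex set $U_t\subseteq U_{t-1}$ with $U_t\cap H_t$ enumerable in $F$.

The pair $(F,U_k)$ follows the path to $v^*$. Since $\ell(w_t)=\ell(v)+1$ and $\sum_tN_{w_t}\le N_v$,
$$|U\setminus U_k|\le11\,\tau^{-\operatorname{rk}F}\sum_ta_{w_t}\le\delta.$$

Because $U$ is $\delta$-robust, we get $|U_k|\ge\delta\ge E^{-9/10}$, using (3). Now consider any projection $\pi$ in the definition of robustness, of relative rank $j$. The set $T=\pi(U_k)$ satisfies $|U\setminus\pi^{-1}(T)|\le\delta$, so $\operatorname{vol}T>\sigma^j$.

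Thus Lemma 6 applies to $U_k$ and gives a set $S\subseteq U_k$. It lies in the label of every light edge on the path to $v^*$. By part (i), it also lies in the label of every heavy edge. So $S$ is contained in the cell of $v^*$, and part (ii) completes the proof. ∎

## 7. Proof of Theorem 1

### The lattice

We use two more published results.

* Shapira and Weiss [SW], using Thunder's mean value formula, show that there is an absolute constant $c_3\ge1$ with the following property. With probability tending to $1$, in a Haar-random lattice $\mathcal L\subset\mathbb R^n$ of determinant $1$, every sublattice of rank $j$, for $1\le j<n$, has determinant at least $(n/c_3)^{j(n-j)/(2n)}$.
* Seysen [Se] shows that every lattice of rank $n$ has a basis $(b_i)$, with dual basis $(b_i^*)$, such that $\|b_i\|\,\|b_i^*\|\le2^{O(\log^2n)}$ for all $i$.

Fix such a lattice $\mathcal L$. The cases $j=1$ and $j=n-1$ show that all nonzero vectors of $\mathcal L$ and of $\mathcal L^*$ have length at least $1$. So $\mathcal L^*$ has a basis matrix $B_0$ with $\|B_0\|,\|B_0^{-1}\|\le2^{O(\log^2n)}$.

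Round the entries of $12\Gamma B_0$ to $O(\log^2n)$ binary places, so that the result is
$$B=(I+\Delta)\,12\Gamma B_0\quad\text{with}\quad\|\Delta\|\le n^{-2}.$$
Let $\Lambda=B\mathbb Z^n$. Then $\det\Lambda\ge\frac12(12\Gamma)^n$, and every module $M$ of rank $j<n$ satisfies
$$\det M\ge(24\Gamma)^{-j}(n/c_3)^{j(n-j)/(2n)}.$$

For $j\le n/2$ this is at least $n^{j/5}$, because $\Gamma\le n^{1/100}$. For $n/2<j\le n-m/2$ it is at least $(24c_3)^{-n}n^{m/8-m/100}\ge E^3$, by (3). So (H1) and (H2) hold.

The $\ell_1$-ball of radius $2n\Gamma$ has volume at most $(4e\Gamma)^n<\det\Lambda$. Hence some translate of it, centred in $B[0,1)^n$, misses $\Lambda$. Rounding its centre gives $t\in\mathbb Z^n$, with $O(\log^2n)$-bit entries, such that
$$\|Bx-t\|_1>n\Gamma\qquad\text{for all }x\in\mathbb Z^n.\tag{9}$$

### Part (a)

Let $P=\{x:\|Bx-t\|_\infty\le\frac12\}$. Clearing the common denominator gives the required description. By (9), the $\Gamma$-dilate of $P$ has no integer point.

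A $q$-row refutation of size $N$ gives a binary space partition of $P$ with $N$ cells, as follows. At an internal node, test $H_1,\dots,H_k$ in order and pass to the child of the first halfspace that contains the point. The points that lie in none of them form a cell, and this cell has no point with $Ax\in\mathbb Z^q$. Each leaf of the refutation gives an empty cell.

The map $x\mapsto Bx$ takes $P$ to a unit cube and takes integer linear forms to vectors of $\Lambda^*$. No cell has the property in Theorem 2. Hence $N>E^{1/7}=n^{m/7000}$.

### Part (b)

Take $f=B^{-1}t$ and the $2n$ rays $\pm n\Gamma B^{-1}e_i$. The relaxation is then
$$Bx-t=n\Gamma(s^+-s^-),\qquad s^+,s^-\ge0.$$
By (9), the cross-polytope $\{x:\|Bx-t\|_1\le n\Gamma\}$ is lattice-free. Its intersection cut is $\sum_js_j\ge1$.

The affine map $x\mapsto(x,s^+,s^-)$ with
$$s^\pm=\frac1{n\Gamma}\Big(\tfrac14\mathbf 1\pm\tfrac12(Bx-t)\Big)$$
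embeds $P$ in the relaxation, and $\sum_js_j=1/(2\Gamma)$ on its image. So a sequence of $k$ cuts that implies $\sum_js_j\ge1/\Gamma$ pulls back to a $q$-row refutation of $P$ of size $k+1$. Now apply part (a).

### Part (c)

Project onto the integer variables. By the flatness theorem, in the form given in [RR], some primitive integer form takes only $O(n\log^2n)$ integer values on the set. Split branching with $O(n\log^2n)$ nodes reduces the problem to the corresponding hyperplane sections. Repeat inside each hyperplane, for $m$ levels in all.

Each remaining node lies in a flat on which $m$ rows of a unimodular matrix have fixed integer values. Let $A$ consist of the other $q$ rows. The node has no point with $Ax\in\mathbb Z^q$, so one $q$-row cut empties it. The total size is $n^{O(m)}$. ∎
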